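\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[english]{babel}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\Sp}{\mathbb S}
\newcommand{\X}{\mathbb X}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Po}{\mathcal P}
\newcommand{\Eu}{\boldsymbol{\Gamma}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{\sc Eisenstein series and absolutely continuous spectrum for dissipative Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Laplacian on a hyperbolic manifold $\Gamma\backslash\Hy^{n+1}$ has absolutely continuous spectrum of infinite multiplicity on $[n^2/2,\infty)$ as soon as $\Gamma$ has a wandering set of positive measure at infinity. The group may be infinitely generated and its limit set may be the whole sphere. We continue its Eisenstein series up to the corresponding part of the critical line and show that they satisfy the classical orthogonality relations. The spectral result extends to all rank one symmetric spaces, and to manifolds with $\mathrm{Ric}\geq -n$ and maximal volume growth, for which the volume condition is optimal. The main tool is a weighted $L^p$ resolvent estimate in which $p$ depends on the spectral parameter.
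\end{abstract}

\section{Introduction, main results and notation}

This paper is about the absolutely continuous spectrum of the Laplacian on hyperbolic manifolds $M=\Gamma\backslash\Hy^{n+1}$ which have no model at infinity. Here $n\geq1$ and $\Gamma$ is a torsion free discrete group of isometries, possibly infinitely generated. Our only assumption is that $\Gamma$ is {\it dissipative}: some subset of the sphere at infinity $\Sp^n$ has positive Lebesgue measure and pairwise disjoint translates under $\Gamma$. By results of Pommerenke \cite{Pom1,Pom2} and Sullivan \cite{Sul} (see also \cite{Kai}), this holds if and only if a Dirichlet domain meets $\Sp^n$ in a set of positive measure, and also if and only if the balls of $M$ have maximal volume growth,
\begin{equation}
\lim_{R\to\infty}e^{-nR}\vol B(o,R)>0. \label{growth}
\end{equation}

When $\Gamma$ is geometrically finite of infinite covolume, the spectrum above $n^2/4$ is known to be absolutely continuous, of infinite multiplicity, and described by analytically continued Eisenstein series. We refer to Patterson \cite{Pat1}, Lax-Phillips \cite{LaPh}, Mazzeo-Melrose \cite{MaMe}, Froese-Hislop-Perry \cite{FHP}, Bunke-Olbrich \cite{BuOl} and Guillarmou-Mazzeo \cite{GuMa}. These works rely on a description of the ends of $M$, which provides a parametrix, a conjugate operator or a comparison dynamics. The same is true of Epstein's study \cite{Eps} of periodic, geometrically infinite manifolds. General Fuchsian groups were considered early on \cite{Els,Pat2}, but a dissipative group may have the whole sphere as its limit set, and then $M$ does not even contain an embedded half space. To our knowledge, it has remained open whether such a manifold must have any absolutely continuous spectrum, and whether its Eisenstein series reach the critical line.

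We answer both questions positively.

\medskip

We first introduce some notation.

All manifolds are complete, connected, without boundary and of dimension $n+1$. We write $dv$ for the volume, $H=-\Delta\geq0$ for the self-adjoint Laplacian on $L^2(M)$, and $r=d(o,\cdot)$ for the distance to a base point $o$. The space of bounded functions with compact support is $L^\infty_c(M)$. The spectral measure of $f\in L^2(M)$ is $\mu_f$, and $\mu_f'$ is the density of its absolutely continuous part. We say that $H$ has {\it absolutely continuous spectrum of infinite multiplicity} on an interval if the multiplicity of its absolutely continuous part is infinite at almost every point of this interval.

Given $h>0$ (with $h=n$ for hyperbolic manifolds), we parametrize the energy $z$ by
\begin{equation}
\rho=h/2,\qquad s=\rho+w,\qquad w=\varepsilon+i\lambda,\qquad z=s(h-s)=\rho^2-w^2, \label{param}
\end{equation}
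and we work in the connected open set
$$\Omega_h=\{s\in\C \ :\ \re s>\rho,\ \ |s-\rho|>\rho\},$$
on which $z\notin[0,\infty)$. Its boundary points $\rho+i\lambda$, $\lambda>\rho$, correspond to the energies $\rho^2+\lambda^2>h^2/2$. Limits at such points are always non tangential.

Let $\X$ be a rank one symmetric space of non compact type, and $h$ its volume entropy. We identify its sphere at infinity with the unit sphere $\Sp^n$ at $o\in\X$, equipped with its usual measure $d\xi$, and we set
$$y_{t,\xi}=\exp_o(t\xi),\qquad P(y,\xi)=\lim_{t\to\infty}e^{t-d(y,y_{t,\xi})}.$$
The limit is an increasing one. For a torsion free discrete group $\Gamma$ of isometries of $\X$, we put
\begin{equation}
F=\{\xi\in\Sp^n\ :\ P(\gamma o,\xi)\leq1\ \mbox{ for all }\gamma\in\Gamma\}. \label{defF}
\end{equation}
Thus $\xi\in F$ if and only if $d(y_{t,\xi},\Gamma o)=t$ for all $t\geq0$. In other words, $F$ is the trace at infinity of the Dirichlet domain, or the set of directions of the rays (minimizing half geodesics) of $\Gamma\backslash\X$ issued from $o$. Our main result is the following.

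\begin{theo}\label{theo1}
Let $\X$ be a rank one symmetric space of non compact type with volume entropy $h$, and let $\Gamma$ be a dissipative torsion free discrete group of isometries of $\X$. Then the Laplacian on $\Gamma\backslash\X$ has absolutely continuous spectrum of infinite multiplicity on $[h^2/2,\infty)$.
\end{theo}

There is no condition on the critical exponent, the injectivity radius, the cusps or the rate of convergence in \eqref{growth}. Here are two classical families of examples.

\begin{coro}\label{coro}
Let $M$ be a Riemann surface of Widom type, or the complement in the Riemann sphere of a compact set $K\subset\R$ of positive length. Then the Laplacian of the hyperbolic metric of $M$ has absolutely continuous spectrum of infinite multiplicity on $[1/2,\infty)$.
\end{coro}

When $K$ is a Cantor set, the corresponding Fuchsian group is infinitely generated and its limit set is the whole circle.

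\medskip

We next describe this spectrum more precisely for $\X=\Hy^{n+1}$. For $f\in L^\infty_c(M)$ and $\xi\in F$, consider the Eisenstein series
$$E(y,\xi,s)=\sum_{\gamma\in\Gamma}P(\gamma y,\xi)^s,\qquad E_f(s)(\xi)=\int_Mf(y)E(y,\xi,s)\,dv(y).$$
The latter converges in $L^1(F)$ for $\re s>n$. We denote Euler's function by $\Eu$.

\begin{theo}\label{theo2}
Let $\Gamma$ be a dissipative torsion free discrete group of isometries of $\Hy^{n+1}$.

\noindent i) For all $f\in L^\infty_c(M)$, the map $s\mapsto E_f(s)\in L^1(F)$ extends holomorphically to $\Omega_n$.

\noindent ii) For almost every $\lambda>n/2$, it has a weak limit $E_f(n/2+i\lambda)$, which belongs to $L^2(F)$.

\noindent iii) The formula
$$(\F f)(\lambda,\cdot)=(2\pi)^{-\frac{n+1}{2}}\,\frac{\Eu(n/2+i\lambda)}{\Eu(i\lambda)}\,E_f(n/2+i\lambda)$$
defines a bounded operator $\F:L^2(M)\to L^2\big((n/2,\infty)\times F,\,d\lambda\,d\xi\big)$ such that, for all bounded Borel functions $\varphi$,
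$$\F\varphi(H)=\varphi(n^2/4+\lambda^2)\F,\qquad\F\F^*=1.$$
\end{theo}

Hence $\F^*$, which forms wave packets of Eisenstein series, is an isometry, with the same Plancherel density as on $\Hy^{n+1}$.

\medskip

The group plays a small role in the proof of Theorem \ref{theo1}, and we also obtain a Riemannian version.

\begin{theo}\label{theo3}
i) If $\mathrm{Ric}\geq-n$ on $M$ and \eqref{growth} holds, then $H$ has absolutely continuous spectrum of infinite multiplicity on $[n^2/2,\infty)$.

\noindent ii) For every positive function $\eta$ tending to $0$ at infinity, there is a complete metric on $\R^{n+1}$, with sectional curvature in $[-1,0]$ and $\vol B(o,R)\geq\eta(R)e^{nR}$ for large $R$, whose Laplacian has no absolutely continuous spectrum.
\end{theo}

The results we know under a mere lower bound on the Ricci curvature describe the spectrum as a set. For instance, Mari, Ranieri, Sampaio and Vit\'orio \cite{MRSV} show that it equals $[n^2/4,\infty)$ if $\mathrm{Ric}\geq-n$ and if its bottom is $n^2/4$. Results on absolute continuity, such as \cite{FrHi,Kum}, assume ends which are products and on which the metric is controlled pointwise.

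We stress two limitations. We do not exclude the presence of some singular spectrum. Also, we prove nothing on the interval $[h^2/4,h^2/2]$, and we do not know whether our theorems hold there. The following heuristic remark shows where the value $n^2/2$ comes from. In curvature $-\alpha^2$, a wave of energy $E$ has group velocity $2(E-\alpha^2n^2/4)^{1/2}$, so the volume it occupies grows at the exponential rate
$$2\alpha n\,(E-\alpha^2n^2/4)^{1/2}.$$
This rate is maximal at $\alpha=1$, among all $\alpha\leq1$, exactly when $E\geq n^2/2$. At lower energies, waves spread faster in the parts of $M$ where the volume grows more slowly, and our assumptions give no control on these parts.

\medskip

Let us describe the method. One expects the function
$$u_s=(H-z)^{-1}f,\qquad s\in\Omega_h,$$
to behave like $e^{-sr}\A f(s)$ along the rays, with an amplitude $\A f(s)$ which is holomorphic in $s$. For real $s>h$, a comparison argument shows that this amplitude is not zero. Near the critical line, its square should be bounded by the Poisson integral of the spectral measure,
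$$\Po_f(s)=\frac1\pi\int\frac{|\im z|}{|E-z|^2}\,d\mu_f(E).$$
These two facts suffice, in view of the following lemma.

\begin{lemm}\label{Privalov}
Let $f_1,\dots,f_N\in L^2(M)$ and let $\Phi_1,\dots,\Phi_N:\Omega_h\to\C^N$ be holomorphic maps whose values at some point are linearly independent. Assume that, for all $c\in\C^N$ and $\lambda_0>\rho$,
\begin{equation}
\limsup_{s\to\rho+i\lambda_0}\Big|\sum c_j\Phi_j(s)\Big|^2\leq C_{\lambda_0}\limsup_{s\to\rho+i\lambda_0}\Po_{f}(s),\qquad f=\sum c_jf_j. \label{hypPrivalov}
\end{equation}
Then the absolutely continuous part of $H$ has multiplicity at least $N$ almost everywhere on $[h^2/2,\infty)$.
\end{lemm}

\begin{proof}
Let $m(E)$ be the density of the matrix valued measure $B\mapsto(\langle1_B(H)f_j,f_k\rangle)_{j,k}$. It is the Gram matrix of the $f_j$ in the fibre at $E$ of the absolutely continuous subspace, so we have to show that it is invertible almost everywhere. By Fatou's theorem, for almost every $\lambda_0$ and all $c$, $\Po_f(s)$ tends to $\sum c_j\bar c_k\,m_{jk}(\rho^2+\lambda_0^2)$. At such a point, the $\Phi_j$ are non tangentially bounded. If moreover $m(\rho^2+\lambda_0^2)$ is singular, a non trivial combination of the $\Phi_j$ tends to $0$, hence so does $\det(\Phi_1,\dots,\Phi_N)$. By Privalov's uniqueness theorem \cite[Ch.~XIV, \S1]{Zyg}, a holomorphic function which is not identically zero has non tangential limit $0$ only on a null set.
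\end{proof}

The idea of bounding the spectral density from below by the boundary values of a non zero holomorphic function is classical. It underlies the work of Deift-Killip \cite{DeKi} on the line, and that of Denisov \cite{Den} on trees and in higher dimension. The difficulty here is to bound $\A f(s)$ at all. Since $H$ may have spectrum everywhere in $[0,\rho^2)$, the $L^2$ estimates of Combes-Thomas \cite{CoTh} do not give the exact rate $e^{-sr}$, and any exponential loss destroys the amplitude. We recover the exact rate in $L^p$, with $p$ given by
\begin{equation}
\frac2p=\re\frac{s}{s-\rho}. \label{defp}
\end{equation}
For this exponent, the weighted energy identity can be written in terms of a positive quadratic form without differentiating $\nabla r$, so the cut locus never enters. The positivity is the usual sectoriality of the Laplacian on $L^p$ (see \cite{LiPe}), and it turns out to be equivalent to $|s-\rho|>\rho$. Finally, $p$ tends to $2$ at the critical line, where the estimate becomes a bound by the spectral density.

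\medskip

In Section \ref{secLp}, we prove the $L^p$ estimate, which holds on every complete manifold. In Section \ref{secamp}, we construct the amplitude and obtain a general criterion for the presence of absolutely continuous spectrum. Section \ref{secproofs} contains the proofs of the results above, except for the example of Theorem \ref{theo3}, which is built in Appendix \ref{appex}.

\section{A weighted $L^p$ estimate for the resolvent}\label{secLp}

In this section, $M$ is any complete manifold, $h>0$ is arbitrary and $s\in\Omega_h$.

\subsection{Algebraic identities}

With the notation \eqref{param}, the definition \eqref{defp} reads $2/p=1+\rho\varepsilon/|w|^2$, so that $1<p<2$. We also set
\begin{equation}
\beta=-\re\frac zw=\varepsilon\Big(1-\frac{\rho^2}{|w|^2}\Big)>0,\qquad b=p\beta=p\re s-h. \label{defb}
\end{equation}
The last equality holds since $\re s-h/p=\varepsilon-\rho^2\varepsilon/|w|^2$. The dot below denotes the complex {\it bilinear} extension of the Euclidean scalar product. For $Z=Z_1+iZ_2$ with $Z_1,Z_2\in\R^{n+1}$, we define the real quadratic form
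$$Q(Z)=\re\frac{(pZ_1-Z)\cdot Z}{w}.$$

\begin{lemm}\label{algebra}
There is a constant $C_s$, locally bounded on $\Omega_h$, such that
\begin{equation}
|w|^{-2}|Z|^2\leq C_s\,Q(Z). \label{positive}
\end{equation}
Moreover, for all $a\in\R$ and all real unit vectors $\nu$,
\begin{equation}
Q(Z+sa\nu)=Q(Z)+ba\re\frac{Z\cdot\nu}{w}+\beta a^2. \label{square}
\end{equation}
\end{lemm}

\begin{proof}
We have
$$|w|^2Q(Z)=\varepsilon\big((p-1)|Z_1|^2+|Z_2|^2\big)+\lambda(p-2)Z_1\cdot Z_2.$$
This form is positive definite if and only if $(2-p)^2\lambda^2<4(p-1)\varepsilon^2$, that is $(2-p)|w|<p\varepsilon$. Since $(2-p)/p=\rho\varepsilon/|w|^2$, this is the condition $|w|>\rho$. The coefficients are continuous in $s$, and \eqref{positive} follows.

We now expand $Q(Z+sa\nu)$ in powers of $a$. The coefficient of $a$ is
$$\re\Big(\frac{p\re s-2s}{w}\,Z\cdot\nu\Big)+p\re\Big(\frac sw\Big)Z_1\cdot\nu.$$
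Here $p\re s-2s=b-2w$ and $p\re(s/w)=2$, so it equals $b\re(Z\cdot\nu/w)$. The coefficient of $a^2$ is the real part of $(p\re s-s)s/w=(bs+z)/w$, which is $2b/p-\beta=\beta$.
\end{proof}

\subsection{The a priori estimate}

For a function $u$, we write $u^*=|u|^{p-2}\bar u$, with $u^*=0$ where $u=0$. Given $f\in L^\infty_c(M)$, supported in $\{r\leq R_f\}$, we set
$$S_f(s)=\re\Big(\frac1w\int_Me^{br}f\,u_s^*\,dv\Big).$$
This quantity only involves $u_s$ on the support of $f$. It nevertheless controls $u_s$ at infinity.

\begin{prop}\label{apriori}
We have $S_f(s)\geq0$ and, for all $T\geq\max(4,R_f)$,
\begin{equation}
\frac{1-T^{-1/2}}{T}\int_{T<r<2T}|e^{sr}u_s|^p\,e^{-hr}dv\ \leq\ (1+C_sT^{-1/2})\,S_f(s). \label{main}
\end{equation}
\end{prop}

\begin{proof}
Let $u_k\in H^1_0(B(o,k))$ solve $(-\Delta-z)u_k=f$ in $B(o,k)$. The form
$$\re\Big(\frac1w\big(\|\nabla u\|^2-z\|u\|^2\big)\Big)=\frac{\varepsilon}{|w|^2}\|\nabla u\|^2+\beta\|u\|^2$$
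is coercive on $H^1(M)$, and the union of the spaces $H^1_0(B(o,k))$ is dense in $H^1(M)$ by completeness. Hence $u_k\to u_s$ in $H^1(M)$, by C\'ea's lemma. Both sides of \eqref{main} are continuous under $L^2$ convergence, so it suffices to prove the result with $u=u_k$ in place of $u_s$. We call $S$ the corresponding right hand side term $S_f(s)$. All the integrals below are then over a relatively compact set.

Put $a=|u|^{p/2}$ and $Z=a\nabla u/u$, with $Z=0$ where $u=0$. Where $u\neq0$,
$$u\,u^*=a^2,\qquad u^*\nabla u=aZ,\qquad\nabla u^*\cdot\nabla u=(pZ_1-Z)\cdot Z.$$
We claim that $Z\in L^2$ and that, for every real locally Lipschitz function $\phi$,
\begin{equation}
\int\phi\big((pZ_1-Z)\cdot Z-za^2\big)dv+\int aZ\cdot\nabla\phi\,dv=\int\phi fu^*dv. \label{weak}
\end{equation}
To see this, let $\tau=(|u|^2+\delta)^{1/2}$ with $\delta>0$, and test the equation against $\phi\,\tau^{p-2}\bar u$, which belongs to $H^1_0(B(o,k))$. The expression
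$$\nabla(\tau^{p-2}\bar u)\cdot\nabla u=\tau^{p-2}|\nabla u|^2+(p-2)\tau^{p-4}\re(\bar u\nabla u)\cdot\bar u\nabla u$$
has modulus at most $2\tau^{p-2}|\nabla u|^2$ and real part at least $(p-1)\tau^{p-2}|\nabla u|^2$. For $\phi=1$, we get
$$(p-1)\int\tau^{p-2}|\nabla u|^2dv\leq\int|zu+f|\,|u|^{p-1}dv<\infty.$$
Since $\nabla u=0$ almost everywhere on $\{u=0\}$, monotone convergence as $\delta\to0$ gives $Z\in L^2$. Dominated convergence then gives \eqref{weak}.

Let $\nu=\nabla r$, which is a unit vector almost everywhere, and $Y=Z+sa\nu$. We take $\phi=e^{br}\theta(r)$, where $\theta$ is Lipschitz and equal to $1$ on $[0,R_f]$. We divide \eqref{weak} by $w$ and take the real part. By \eqref{defb} and \eqref{square}, the terms containing $\theta$ add up to $e^{br}\theta\,Q(Y)$. In the term containing $\theta'$, we write $Z=Y-sa\nu$ and use \eqref{defp}. We obtain
\begin{equation}
\int e^{br}\theta(r)\,Q(Y)\,dv-\int e^{br}\theta'(r)\Big(\frac2p\,a^2-a\re\frac{Y\cdot\nu}{w}\Big)dv=S. \label{identity}
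\end{equation}
For $\theta=1$, this reads
\begin{equation}
\int e^{br}Q(Y)\,dv=S, \label{radiation}
\end{equation}
and in particular $S\geq0$. Next let $\theta$ be equal to $1$ on $[0,T]$, affine on $[T,2T]$ and equal to $0$ on $[2T,\infty)$. Dropping the first term of \eqref{identity} and using $2/p\geq1$, we get
$$\frac1T\int_{T<r<2T}e^{br}\big(a^2-a|Y|/|w|\big)\,dv\leq S.$$
By \eqref{positive}, $a|Y|/|w|\leq T^{-1/2}a^2+C_sT^{1/2}Q(Y)$. Together with \eqref{radiation} and $e^{br}a^2=|e^{sr}u|^pe^{-hr}$, this yields \eqref{main}.
\end{proof}

We now compare $S_f$ with the spectral measure near the critical line.

\begin{lemm}\label{boundary}
Let $f\in L^\infty_c(M)$ and let $I\subset(\rho,\infty)$ be a compact interval. There is a constant $C$ such that, for all $s=\rho+\varepsilon+i\lambda$ with $0<\varepsilon\leq1$ and $\lambda\in I$,
\begin{equation}
S_f(s)\leq\frac\pi\lambda\Po_f(s)+C\varepsilon^{1/4}\big(1+\Po_f(s)\big). \label{SP}
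\end{equation}
Furthermore, $\int_I\Po_f(\rho+\varepsilon+i\lambda)\,d\lambda\leq C$.
\end{lemm}

\begin{proof}
Since $\im z=-2\varepsilon\lambda$, the spectral theorem gives
\begin{equation}
\im\int f\bar u_s\,dv=2\varepsilon\lambda\|u_s\|^2=\pi\Po_f(s). \label{Stone}
\end{equation}
Therefore
$$\re\Big(\frac1w\int f\bar u_s\,dv\Big)\leq\frac\pi\lambda\Po_f(s)+C\varepsilon\|u_s\|.$$
In the range considered, $b$ and $2-p$ are $O(\varepsilon)$, and $p-1$ is bounded away from $0$. From $|t^{p-1}-t|\leq(2-p)\max(t^{p-1},t)|\log t|$ for $t>0$, we deduce that
$$|e^{br}u_s^*-\bar u_s|\leq C\varepsilon(1+|u_s|^{3/2})$$
on the support of $f$. Thus $S_f(s)\leq\pi\lambda^{-1}\Po_f(s)+C\varepsilon(1+\|u_s\|^{3/2})$. By \eqref{Stone}, $\varepsilon\|u_s\|^{3/2}\leq C\varepsilon^{1/4}\Po_f(s)^{3/4}$, which proves \eqref{SP}. The last statement follows from Fubini's theorem, since $|\im z|$ is comparable to $\varepsilon$ and $\partial_\lambda\re z=2\lambda$.
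\end{proof}

\section{Applications to manifolds of exponential growth}\label{secamp}

\subsection{The amplitude at infinity}

We now make three assumptions on $M$ and $h$. We write $y_{t,\xi}=\exp_o(t\xi)$ in $M$ as well.

\smallskip

\noindent{\it (a) Volume along rays.} There are a Borel set $F$ of directions of rays issued from $o$, a finite non zero measure $\omega$ on $F$, and numbers $\kappa_T$ tending to $1$ as $T\to\infty$, such that, for all large $T$ and all Borel functions $\psi\geq0$,
$$\int_T^{2T}\!\!\int_F\psi(y_{t,\xi})\,d\omega(\xi)\,dt\leq\kappa_T\int_{T<r<2T}\psi\,e^{-hr}dv.$$

\noindent{\it (b) Lower bound on one Green function.} For some real $s_0>h$ and some $c>0$, the kernel of $(H-s_0(h-s_0))^{-1}$ is at least $c\,e^{-s_0d(y,y')}$.

\smallskip

\noindent{\it (c) Volume of unit balls.} For some $c>0$ and all $y\in M$, $\vol B(y,1)\geq c\,e^{-hr(y)}$.

\smallskip

For $f\in L^\infty_c(M)$, $s\in\Omega_h$ and $T$ large, consider the averages
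$$\A_Tf(s)(\xi)=\frac1T\int_T^{2T}e^{st}u_s(y_{t,\xi})\,dt,\qquad\xi\in F.$$
By {\it (a)}, $\A_Tf$ is holomorphic with values in $L^2(\omega)$. By Jensen's inequality, {\it (a)} and Proposition \ref{apriori},
$$\|\A_Tf(s)\|^p_{L^p(\omega)}\leq\kappa_T\,\frac{1+C_sT^{-1/2}}{1-T^{-1/2}}\,S_f(s).$$
We fix a free ultrafilter on the integers $T$, and define $\A f(s)$ as the weak limit of $\A_Tf(s)$ along it, in the reflexive space $L^p(\omega)$. It depends linearly on $f$. Below, $\langle\cdot,\cdot\rangle_\omega$ is the sesquilinear pairing associated with $\omega$.

\begin{prop}\label{amplitude}
Assume (a). The map $s\mapsto\A f(s)\in L^1(\omega)$ is holomorphic on $\Omega_h$, and
\begin{equation}
\|\A f(s)\|^p_{L^p(\omega)}\leq S_f(s). \label{AS}
\end{equation}
For all $1\leq q<2$ and $\lambda_0>\rho$,
\begin{equation}
\limsup_{s\to\rho+i\lambda_0}\|\A f(s)\|^2_{L^q(\omega)}\leq\omega(F)^{\frac2q-1}\,\frac{\pi}{\lambda_0}\,\limsup_{s\to\rho+i\lambda_0}\Po_f(s). \label{AP}
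\end{equation}
\end{prop}

\begin{proof}
The weak lower semicontinuity of the norm gives \eqref{AS}. Since $S_f(s)$ and $C_s$ are locally bounded, the holomorphic functions $\langle\A_Tf(s),g\rangle_\omega$ form a normal family for each $g\in L^\infty(\omega)$. Their limit along the ultrafilter is therefore holomorphic. So $\A f$ is weakly holomorphic, hence holomorphic. Finally, $p\to2$ as $s\to\rho+i\lambda_0$, and \eqref{AP} follows from H\"older's inequality, \eqref{AS} and \eqref{SP}.
\end{proof}

\subsection{A criterion for absolutely continuous spectrum}

It remains to see that there are many non zero amplitudes. It is enough to check this at the single point $s_0\in\Omega_h$, where positivity is available.

\begin{prop}\label{rank}
Assume (a), (b) and (c). Then the functions $\A f(s_0)$, $f\in L^\infty_c(M)$, span an infinite dimensional space.
\end{prop}

\begin{proof}
We take $s=s_0$ throughout. Let $(y_j)$ be a dense sequence in $M$, $f_j$ the characteristic function of $B(y_j,1)$ and $V_j=\vol B(y_j,1)$. Since $z<0$ and the heat semigroup is contractive on $L^p$, we have $\|(H-z)^{-1}f_j\|_{L^p}\leq|z|^{-1}V_j^{1/p}$. By \eqref{AS} and H\"older's inequality,
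\begin{equation}
\|\A f_j(s)\|^p_{L^p(\omega)}\leq Ce^{br(y_j)}V_j. \label{upper}
\end{equation}
On the other hand, $d(y_{t,\xi},y)\leq t-R+d(y_{R,\xi},y)$ for $t\geq R$. Hence {\it (b)} gives, for all $T\geq R$,
$$\A_Tf_j(s)(\xi)\geq c\,e^{s(R-d(y_{R,\xi},y_j)-1)}V_j.$$
The right hand side does not depend on $T$, so this inequality passes to the weak limit. For $\omega$-almost every $\xi$ and all integers $j$ and $R$, we thus have
\begin{equation}
\A f_j(s)(\xi)\geq c\,e^{s(R-d(y_{R,\xi},y_j)-1)}V_j. \label{lower}
\end{equation}

Suppose that the $\A f_j(s)$ span a finite dimensional space. Expanding them in a basis, we find an almost everywhere finite function $K$ such that $|\A f_j(s)(\xi)|\leq K(\xi)\|\A f_j(s)\|_{L^p(\omega)}$ for almost every $\xi$ and all $j$. Since $\omega\neq0$, we can fix a point $\xi$ where this and \eqref{lower} hold. For each integer $R$, choose $j$ with $d(y_{R,\xi},y_j)\leq1$. Then \eqref{upper} and \eqref{lower} give $(e^{sR}V_j)^p\leq Ce^{bR}V_j$, with $C$ independent of $R$. As $b=ps-h$, this means that
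$$V_j^{\,p-1}\leq Ce^{-hR}.$$
Since $0<p-1<1$, this contradicts {\it (c)} for large $R$.
\end{proof}

\begin{theo}\label{criterion}
Under assumptions (a), (b) and (c), $H$ has absolutely continuous spectrum of infinite multiplicity on $[h^2/2,\infty)$.
\end{theo}

\begin{proof}
Let $N\geq1$. By Proposition \ref{rank}, there are $f_1,\dots,f_N\in L^\infty_c(M)$ and $g_1,\dots,g_N\in L^\infty(\omega)$ such that the vectors $\Phi_j(s)=(\langle\A f_j(s),g_k\rangle_\omega)_{1\leq k\leq N}$ are independent at $s_0$. By Proposition \ref{amplitude} with $q=1$, they are holomorphic and satisfy \eqref{hypPrivalov}. Lemma \ref{Privalov} applies, and $N$ is arbitrary.
\end{proof}

\section{Proofs of the main results}\label{secproofs}

\subsection{Proof of Theorem \ref{theo1}}

We check the three assumptions. Recall that $P(y,\xi)^hd\xi$ is the visual measure seen from $y\in\X$. For every isometry $\gamma$ and every measurable $A\subset\Sp^n$, we have
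\begin{equation}
\int_AP(\gamma y,\xi)^hd\xi=\int_{\gamma^{-1}A}P(y,\xi)^hd\xi,\qquad P(\gamma^{-1}y,\gamma^{-1}\xi)=\frac{P(y,\xi)}{P(\gamma o,\xi)}. \label{cocycle}
\end{equation}
Let us recall why the set \eqref{defF} has positive measure (see \cite{Sul,Kai}). If $A$ has positive measure and disjoint translates, the first identity shows that $\sum_\gamma P(\gamma o,\xi)^h$ is finite almost everywhere on $A$. At such a point, $P(\gamma o,\xi)$ is maximal for some $\gamma$, and then $\gamma^{-1}\xi\in F$ by the second identity. So the translates of $F$ cover $A$ up to a null set.

In polar coordinates, the volume of $\X$ is $J(t)\,dt\,d\xi$, where $J(t)\sim c_\X e^{ht}$ and $J'/J-h$ decays exponentially. The same formula holds in $M=\Gamma\backslash\X$, around any point, up to the cut locus. Rays do not meet the cut locus, so {\it (a)} holds with $d\omega=c_\X\,d\xi$ on $F$. The same formula shows that $\vol B(y,R)/\int_0^RJ$ is non increasing in $R$. Therefore
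\begin{equation}
\vol B(o,1)\leq\vol B(y,r(y)+1)\leq Ce^{hr(y)}\vol B(y,1), \label{balls}
\end{equation}
which is {\it (c)}.

For real $s>h$, the Green function $G_s(d)$ of $\X$ is positive, tends to $+\infty$ at $d=0$, and is a decaying solution of $G''+(J'/J)G'=s(s-h)G$. It is thus equivalent to a positive multiple of $e^{-sd}$ at infinity, and $G_s(d)\geq ce^{-sd}$ for all $d>0$. The Green function of $M$ is $\sum_\gamma G_s(d(y,\gamma y'))$, so {\it (b)} holds. Theorem \ref{criterion} gives the result. \qed

\subsection{Proof of Theorem \ref{theo3} i) and of Corollary \ref{coro}}

On $\Hy^{n+1}$, the Green function is given by the classical formula
\begin{equation}
G_s(d)=C(s)e^{-sd}\,{}_2F_1\Big(s,\frac n2;s-\frac n2+1;e^{-2d}\Big),\qquad C(s)=\frac{\Eu(s)}{2\pi^{n/2}\,\Eu(s-n/2+1)}. \label{Green}
\end{equation}
In particular, for real $s>n$, $e^{sd}G_s(d)$ decreases to $C(s)$ as $d\to\infty$.

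Assume that $\mathrm{Ric}\geq-n$ and take $h=n$. By the theorem of Cheeger-Yau \cite{ChYa}, the heat kernel of $M$ is at least that of $\Hy^{n+1}$ at the same time and distance. Taking Laplace transforms and using \eqref{Green}, we get {\it (b)}. The Bishop-Gromov inequality gives \eqref{balls}, hence {\it (c)}.

Let $J(t,\xi)$ be the volume density in polar coordinates at $o$, extended by $0$ beyond the cut locus. By Bishop's theorem, $J(t,\xi)/\sinh^nt$ is non increasing in $t$, with a limit $\vartheta(\xi)\in[0,1]$. By dominated convergence, \eqref{growth} means that $\int\vartheta\,d\xi>0$. So {\it (a)} holds with
$$F=\{\vartheta>0\},\qquad d\omega=2^{-n}\vartheta\,d\xi,\qquad\kappa_T=(1-e^{-2T})^{-n},$$
and Theorem \ref{criterion} proves Theorem \ref{theo3} i).

We turn to the corollary. Fuchsian groups of Widom type are dissipative (of accessible type, in the terminology of \cite{Pom1}, where this is proved), so Theorem \ref{theo1} applies to them. For the complement of $K\subset\R$, we recall a classical argument. Complex conjugation is an isometry of $M$, so the upper half plane is bounded in $M$ by geodesics. It lifts injectively to a convex region $\Pi$ of the unit disc, whose boundary is a rectifiable Jordan curve. The part of $\partial\Pi$ corresponding to $K$ lies on the unit circle and has positive harmonic measure in $\Pi$. It has positive length by the theorem of F. and M. Riesz. By convexity, $\Pi$ contains a geodesic cone over this set. Hence \eqref{growth} holds and Theorem \ref{theo3} i) applies. \qed

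\subsection{Proof of Theorem \ref{theo2}}

Here $h=n$, $F$ is given by \eqref{defF} and $d\omega=2^{-n}d\xi$. We start with two bounds on the Eisenstein series. If $\gamma\neq1$ and $\xi\in F\cap\gamma F$, then $P(\gamma o,\xi)=1$ by \eqref{cocycle}, and this equation defines a null set. The translates of $F$ are thus disjoint up to null sets. Moreover, for $\xi\in F$ and $d(o,y)=t$, we have $P(\gamma y,\xi)\leq e^tP(\gamma o,\xi)\leq e^t$. Using \eqref{cocycle} again, we obtain, for real $s\geq n$,
\begin{align}
e^{(n-s)t}\int_FE(y,\xi,s)\,d\xi&\leq\vol(\Sp^n), \label{E1}\\
e^{(n-s)t}\sum_{\gamma\neq1}\int_FP(\gamma y,\xi)^sd\xi&\leq\int_{\Sp^n\setminus F}P(y,\xi)^nd\xi. \label{E2}
\end{align}
By \eqref{E1}, $E_f$ is holomorphic for $\re s>n$, with values in $L^1(F)$.

\medskip

\noindent{\it Proof of i).} Let $s>n$ be real and let $\tilde f$ be the lift of $f$ to $\Hy^{n+1}$. For $\xi\in F$,
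$$e^{st}u_s(y_{t,\xi})=\int_{\Hy^{n+1}}e^{st}G_s\big(d(y_{t,\xi},y)\big)\tilde f(y)\,dv(y).$$
On the support of $\tilde f$, we have $d(y_{t,\xi},y)\geq t-R_f$, because $d(y_{t,\xi},\Gamma o)=t$. By \eqref{Green}, the integrand tends to $C(s)P(y,\xi)^s\tilde f(y)$. For $t\geq R_f+1$, it is dominated by a multiple of $P(y,\xi)^s|\tilde f(y)|$, which is integrable on $\Hy^{n+1}\times F$ by \eqref{E1}. So the convergence holds in $L^1(F)$, and
\begin{equation}
\A f(s)=C(s)E_f(s). \label{AE}
\end{equation}
Since $C(s)$ is holomorphic and does not vanish on $\Omega_n$, Proposition \ref{amplitude} shows that $\A f(s)/C(s)$ is the required extension.

\medskip

\noindent{\it Proof of ii).} By \eqref{AP} and Fatou's theorem, at almost every $\rho+i\lambda$ with $\lambda>\rho$, $\A f$ is non tangentially bounded in all the spaces $L^q(\omega)$, $1<q<2$. A holomorphic function has a non tangential limit at almost every point where it is non tangentially bounded \cite[Ch.~XIV, \S1]{Zyg}. We apply this to $\langle\A f(s),g\rangle_\omega$, for $g$ in a countable subset of $L^\infty(\omega)$ which is dense in the duals of these spaces. We obtain, for almost every $\lambda$, a weak limit $\A f(\rho+i\lambda)$ in each $L^q(\omega)$. Letting $q\to2$ in \eqref{AP}, we get
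\begin{equation}
\|\A f(\rho+i\lambda)\|^2_{L^2(\omega)}\leq\frac\pi\lambda\,\mu_f'(\rho^2+\lambda^2). \label{Bessel}
\end{equation}
In view of \eqref{AE}, this proves {\it ii)}.

\medskip

\noindent{\it Proof of iii).} By \eqref{Green} and \eqref{AE}, the operator $\F_0=2^{n/2}\F$ is given by
$$(\F_0f)(\lambda,\cdot)=(2\pi)^{-1/2}\,2i\lambda\,\A f(\rho+i\lambda).$$
It is equivalent to prove the statement for $\F_0$, with values in $L^2(d\lambda\,d\omega)$. Integrating \eqref{Bessel}, we find that, for all Borel sets $B$,
$$\|1_B(\rho^2+\lambda^2)\F_0f\|\leq\|1_B(H)f\|.$$
Thus $\F_0$ extends to a contraction on $L^2(M)$, which satisfies the same inequality. Applying it to $1_{\R\setminus B}(H)f$, we get $1_B(\rho^2+\lambda^2)\F_01_{\R\setminus B}(H)=0$. The same holds with $B$ and $\R\setminus B$ exchanged, so $1_B(\rho^2+\lambda^2)\F_0=\F_01_B(H)$. This proves the intertwining relation.

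To prove that $\F_0\F_0^*=1$, we use test functions located far away along the rays. Fix $g\in L^\infty(F)$, extended by $0$ to $\Sp^n$, and $\chi\in C_c^\infty(\R)$. For large $R$, define $f_R\in L^\infty_c(M)$ by
$$f_R(y_{t,\xi})=\chi(t-R)e^{-\rho t}g(\xi),\qquad t>0,\ \ \xi\in F,$$
and $f_R=0$ elsewhere. Writing $\|g\|$ for the norm in $L^2(\omega)$, we have $\|f_R\|\to\|\chi\|\,\|g\|$ as $R\to\infty$. We set
$$\Psi_R(s)=2w\,e^{-wR}\langle\A f_R(s),g\rangle_\omega,\qquad\hat\chi(w)=\int e^{wt}\chi(t)\,dt.$$

\begin{lemm}\label{test}
For all $\alpha\in C_c^\infty((\rho,\infty))$,
$$\lim_{R\to\infty}\int\Psi_R(\rho+i\lambda)\overline{\alpha(\lambda)}\,d\lambda=\|g\|^2\int\hat\chi(i\lambda)\overline{\alpha(\lambda)}\,d\lambda.$$
\end{lemm}

\begin{proof}
We first consider real $s\geq n$. The kernel
$$e^{(n-s)t}P(y_{t,\zeta},\xi)^s=e^{nt}\Big(1+\frac{e^{2t}-1}{4}|\xi-\zeta|^2\Big)^{-s},\qquad\zeta,\xi\in\Sp^n,$$
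is an approximate identity as $t\to\infty$, with total mass tending to
$$2^n\int_{\R^n}(1+|x|^2)^{-s}dx=\frac{2^n\pi^{n/2}\,\Eu(w)}{\Eu(s)}=\frac{2^n}{2w\,C(s)}.$$
Taking $s=n$, we see that the right hand side of \eqref{E2} at $y=y_{t,\zeta}$, integrated over $\zeta\in F$, tends to $0$. So only the term $\gamma=1$ contributes to the limit of
$$k(t)=2^{-2n}e^{(n-s)t}\int_F\!\int_FE(y_{t,\zeta},\xi,s)\,g(\zeta)\overline{g(\xi)}\,d\xi\,d\zeta,$$
and $2wC(s)k(t)\to\|g\|^2$. For $s>n$, \eqref{AE} now gives
$$\Psi_R(s)=2wC(s)\int\chi(t-R)e^{w(t-R)}(1-e^{-2t})^nk(t)\,dt\ \longrightarrow\ \hat\chi(w)\|g\|^2.$$

We next bound $\Psi_R$ uniformly in $R$, for $s$ in a bounded subset of $\Omega_n$. On the support of $f_R$, which has volume at most $Ce^{nR}$, we have $|r-R|\leq C$ and $|f_R|\leq Ce^{-\rho R}$. By H\"older's inequality, and since $b-\rho+(3-p)\rho=p\varepsilon$,
$$S_{f_R}(s)\leq Ce^{p\varepsilon R}\,\|(H-z)^{-1}f_R\|^{p-1}.$$
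Hence \eqref{AS} yields
\begin{equation}
|\Psi_R(s)|\leq C\big(1+\operatorname{dist}(z,[0,\infty))^{-1}\big). \label{uniform}
\end{equation}
By Vitali's theorem, $\Psi_R(s)\to\hat\chi(w)\|g\|^2$ locally uniformly on $\Omega_n$.

It remains to reach the boundary. For $0<\varepsilon\leq1$, let
$$m_R(\varepsilon)=\int\Psi_R(\rho+\varepsilon+i\lambda)\overline{\alpha(\lambda)}\,d\lambda.$$
By the Cauchy-Riemann equations, derivatives in $\varepsilon$ can be moved to $\alpha$. So \eqref{uniform} gives $|m_R'(\varepsilon)|+|m_R''(\varepsilon)|\leq C/\varepsilon$, and then $|m_R'(\varepsilon)|\leq C(1+|\log\varepsilon|)$. The $m_R$ are thus uniformly equicontinuous on $(0,1]$, and $m_R(0^+)$ tends to the right hand side of the lemma.

Finally, fix $R$. For small $\varepsilon$ we have $p\geq3/2$, so \eqref{AS} and Lemma \ref{boundary} show that the functions $\lambda\mapsto\Psi_R(\rho+\varepsilon+i\lambda)$ are bounded in $L^{3/2}(\operatorname{supp}\alpha)$. They are therefore uniformly integrable, and $m_R(0^+)=\int\Psi_R(\rho+i\lambda)\overline{\alpha(\lambda)}\,d\lambda$.
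\end{proof}

The integral on the left of Lemma \ref{test} is $(2\pi)^{1/2}\langle f_R,\F_0^*(e^{i\lambda R}\alpha\otimes g)\rangle$. By the intertwining relation, $\F_0^*(e^{i\lambda R}\alpha\otimes g)$ and $\F_0^*(\alpha\otimes g)$ have the same norm. Letting $R\to\infty$, we get
$$(2\pi)^{-1/2}\|g\|^2\,\Big|\int\hat\chi(i\lambda)\overline{\alpha(\lambda)}\,d\lambda\Big|\leq\|\chi\|\,\|g\|\,\|\F_0^*(\alpha\otimes g)\|.$$
We take the supremum over $\chi$ of norm $1$. By Plancherel's theorem on $\R$, we obtain $\|\F_0^*(\alpha\otimes g)\|\geq\|\alpha\|\,\|g\|$. The non negative operator $1-\F_0\F_0^*$ therefore vanishes on all the $\alpha\otimes g$, which span a dense subspace. This completes the proof of Theorem \ref{theo2}. \qed

\appendix

\section{Proof of Theorem \ref{theo3} ii)}\label{appex}

We use a rotationally symmetric metric with sparse bumps of curvature, in the spirit of Pearson's potentials \cite{Pea}. Let $q_0\not\equiv0$ be a smooth function supported in $[0,1]$, with $0\leq q_0\leq1$. Given $R_1\geq2$ and $R_{j+1}\geq R_j+j$, set $q=\sum_{j\geq1}q_0(\cdot-R_j)$, and let $\phi$ solve
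$$\phi''=(1-q)\phi,\qquad\phi(0)=0,\qquad\phi'(0)=1.$$
Since $\phi=\sinh$ near $0$, the metric $dt^2+\phi(t)^2g_{\Sp^n}$ is smooth and complete on $\R^{n+1}$. We have $\phi'\geq1$ and $(\phi'^2-\phi^2)'=-2q\phi\phi'\leq0$, so $\phi'^2\leq1+\phi^2$. The radial and tangential curvatures, $q-1$ and $(1-\phi'^2)/\phi^2$, thus lie in $[-1,0]$, and so do all sectional curvatures.

From $(\phi+\phi')'\geq(1-q)(\phi+\phi')$, we get $\phi+\phi'\geq e^{t-j}$ on $[0,R_{j+1}]$. As $\phi'\leq2\phi$ for $t\geq1$, it follows that $\vol B(o,R)\geq c_ne^{n(R-j)}$ for $R_j\leq R\leq R_{j+1}$. We choose the $R_j$ so large that $\eta\leq c_ne^{-nj}$ on $[R_j,\infty)$. This gives the volume bound.

Let $a=\phi'/\phi$. Separating variables, and imposing a Dirichlet condition at $t=1$ (which does not change the absolutely continuous parts), we are reduced to the half line operators
$$-\frac{d^2}{dt^2}+\frac n2a'+\frac{n^2}4a^2+\frac{\mu}{\phi^2},\qquad t\geq1,$$
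where $\mu$ is an eigenvalue of the sphere. We have $0\leq a\leq2$ and $a'=1-q-a^2$, so the potentials are bounded. Since $R_j-R_{j-1}\to\infty$, $a(R_j+\cdot)$ converges locally uniformly to the solution $a_\infty$ of $a_\infty'=1-q_0-a_\infty^2$ which equals $1$ on $(-\infty,0]$. The translates of the potential by $R_j$ then converge to
$$W=\frac n2a_\infty'+\frac{n^2}4a_\infty^2.$$
This function equals $n^2/4$ on $(-\infty,0]$. It is not constant, since uniqueness for the equation $W=n^2/4$ would give $a_\infty\equiv1$ and $q_0\equiv0$.

We now use the following results from \cite[Section 4]{Rem}. If the absolutely continuous part of a half line operator with bounded potential has an essential support $\Sigma$ of positive measure, then every limit of translates of the potential is reflectionless on $\Sigma$. The two Weyl functions of such a limit are non real almost everywhere on $\Sigma$. Finally, two bounded potentials which are reflectionless on $\Sigma$ and agree on a half line are equal.

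If such a set $\Sigma$ existed here, the second fact would give $\Sigma\subset(n^2/4,\infty)$ up to a null set. The constant $n^2/4$ is reflectionless there, so the third fact would give $W\equiv n^2/4$, a contradiction. \qed

\end{document}
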